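# The Size of the Extended-State Density in the Lifshitz Tail Regime on Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the Bethe lattice with branching number $K$, weak unbounded disorder creates absolutely continuous spectrum at the energies $2\sqrt K<|E|<K+1$, outside the band of the hopping term. We determine how large its density is. The typical local density of states is a power $\gamma(E)>1$ of the mean density of states, with an explicit exponent that does not depend on the distribution of the potential. The law holds for Gaussian, stretched exponential and power-law tails. For the Cauchy distribution and other pure power laws it holds up to constant factors. We also find the fractional moments of the local density and the form of its limiting distributions.

*Introduction.—* Regular trees are a classical testing ground for Anderson localization [1,2]. One of their unusual features is that extended states occur at energies where the density of states is extremely small [3,4]. The aim here is to turn this existence statement into an asymptotic formula.

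Let $\mathbb T$ be the regular tree of degree $K+1\ge3$, let $T$ be its adjacency operator, and let
$$H_\lambda=T+\lambda V\quad\text{on }\ell^2(\mathbb T).$$
The $V_x$ are independent, with a common continuous and positive density $\rho$. We assume that as $|v|\to\infty$ one of the following holds, with $\alpha,\kappa>0$:

- **(P)** $\rho(v)=|v|^{-1-\alpha+o(1)}$. In this case put $\ell=\log(1/\lambda)$.
- **(S)** $\rho(v)=\exp\big(-(\kappa+o(1))|v|^\alpha\big)$. In this case put $\ell=\lambda^{-\alpha}$.

The Cauchy and Gaussian distributions and their finite mixtures are included.

Write $G(z)=\langle0|(H_\lambda-z)^{-1}|0\rangle$. The absolutely continuous (*ac*) part of the spectral measure of $|0\rangle$ has density $\pi^{-1}\operatorname{Im}G(E+i0)$. We compare the density of states $\rho_{\rm DOS}(E,\lambda)$, which is the density of the averaged spectral measure, with the typical value
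$$\rho_{\rm typ}(E,\lambda)=\exp\mathbb E\log\big(\pi^{-1}\operatorname{Im}G(E+i0)\big).$$
The latter vanishes in the localized phase.

*The question left open by earlier work.—* Inside the band $[-2\sqrt K,2\sqrt K]$, the *ac* spectrum survives weak disorder and its density is of order one [5–7]. Beyond $|E|=K+1$ the states are localized [8]. The intermediate range
$$2\sqrt K<|E|<K+1\tag{1}$$
was singled out in [2,9]. Aizenman and Warzel [3,4] proved that rare resonances produce *ac* spectrum there.

Drogin and Smart [10] later showed that this spectrum is purely *ac*, for regular potentials with a finite fourth moment. They also proved that the forward Green function is close in probability to its free value, which in (1) is real. Other progress concerns the mobility edge at large $K$ [11,12] and shorter proofs inside the band [13].

These results give the positivity of $\operatorname{Im}G$ in the range (1), but not its size. The closest quantitative work we know is the non-rigorous analysis of [14]. It estimates $\rho_{\rm typ}$ near the critical disorder from a truncated power law for the local density.

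*The new result.—* For $E$ as in (1), the free Lyapunov exponent
$$L=\log\frac{|E|+\sqrt{E^2-4K}}2$$
lies between $\frac12\log K$ and $\log K$. Define
$$\beta=\frac{\log K}{2L}\in(\tfrac12,1),\qquad\gamma=\frac1{2\beta-1}=\frac{L}{\log K-L}\in(1,\infty).$$

**Theorem.** *Let $I$ be a compact interval in the range (1). For all small $\lambda>0$ the spectrum in $I$ is almost surely purely ac, and $\log(1/\rho_{\rm DOS})\asymp\ell$. The following hold as $\lambda\downarrow0$, uniformly for $E\in I$ outside a $\lambda$-dependent null set, with $G=G(E+i0)$.*

*(a) The typical density satisfies*
$$\rho_{\rm typ}=\rho_{\rm DOS}^{\,\gamma+o(1)},\qquad\mathbb E\left|\log\frac{\operatorname{Im}G}{\rho_{\rm typ}}\right|\le C.$$

*(b) For each $0<q\le1$,*
$$\mathbb E(\operatorname{Im}G)^q=\rho_{\rm DOS}^{\,\min\{q\gamma,\ 1+(1-q)\gamma\}+o(1)}.$$

*(c) If $\rho(v)\asymp(1+|v|)^{-1-\alpha}$, then $\rho_{\rm DOS}\asymp\lambda^\alpha$ and $\rho_{\rm typ}\asymp\lambda^{\alpha\gamma}$.*

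*(d) Every limit in distribution of $\operatorname{Im}G/\rho_{\rm typ}$, along $\lambda_n\downarrow0$ and $E_n\to E$, is semistable of index $\beta(E)$. Its Laplace transform is $\exp(-u^\beta\Pi(\log u))$, where $\Pi>0$ has period $2L$.*

For Gaussian disorder, the *ac* density at a typical site is thus $\exp(-\Theta(\lambda^{-2}))$. Its logarithm is asymptotic to $\gamma(E)$ times that of the density of states. Purity, known under the hypotheses of [10], comes out as a by-product.

*A heuristic picture.—* This paragraph is not used in the proof. Let $y$ be the typical value of $\operatorname{Im}G$. It is also the width that a rare bound state acquires from its surroundings. The nearest such state within $y$ of the energy $E$ lies at a distance $R$ given by $K^R\rho_{\rm DOS}\,y\approx1$. It contributes about $e^{-2LR}/y$ to $\operatorname{Im}G$. Equating this with $y$ gives
$$y\approx e^{-LR}\approx\rho_{\rm DOS}^{\,\gamma},\qquad R\approx\frac{\log(1/\rho_{\rm DOS})}{\log K-L}.\tag{2}$$

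The proof obtains the lower bound on $y$ from current conservation along one resonant path, a mechanism that goes back to [3,4]. For the upper bound we follow a fractional moment along a path until it first meets a resonance. The one-step operator in that argument is the transfer operator of [2,11,12].

*Reduction to the real line.—* The tree is bipartite and the hypotheses are invariant under $V\to-V$, so we take $E<0$. Put $g=e^{-L}$ and $a=g+1/g>2$. Then
$$1/g+Kg=-E,\qquad Kg>1>Kg^2,\qquad Kg^{2\beta}=1.$$
Constants $c,C>0$ do not depend on $\lambda$, $\eta$ or $E\in I$, and $\lambda$ is always small. The density of $\lambda V$ is denoted by $\rho_\lambda$.

For $z=E+i\eta$ with $\eta>0$, let $\Gamma$ be the Green function at the root of a forward subtree, and let $Y=\operatorname{Im}\Gamma$. With independent copies $\Gamma_i,\Gamma'$, the standard recursion reads
$$\frac1\Gamma=\zeta-\Gamma_1,\qquad\zeta=\lambda V-z-\sum_{i=2}^K\Gamma_i,\qquad G=\frac1{1/\Gamma-\Gamma'}.\tag{3}$$

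We use the Cauchy projection of [9,10]. It replaces a non-real number $\omega$ by the Cauchy variable with center $\operatorname{Re}\omega$ and width $|\operatorname{Im}\omega|$. It commutes with inversion, and with independent sums within a half-plane. It has two further elementary properties.

- **(F1)** It gives the real interval $[x-\delta,x+\delta]$ probability at least $\frac12$ if and only if $|\omega-x|\le\delta$.
- **(F2)** It preserves the mean of $\log|\omega|$. By subharmonicity, it can only increase the mean of $|\omega-\omega'|^{-s}$ when $s>0$ and $\omega'$ lies in the opposite half-plane.

Let $X$ and $\xi$ be the projections of $\Gamma$ and $\zeta$, and put $W=1/X$. In distribution,
$$W=\xi-X_1,\qquad\xi=U-E-\sum_{i=2}^KX_i,\qquad U=\lambda V+\eta\,\mathcal C,\tag{4}$$
where $\mathcal C$ is standard Cauchy and all summands are independent. Denote the densities of $X$, $W$, $\xi$ by $\nu$, $p$, $f$. Then $\nu(x)=p(1/x)/x^2$, and
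$$p(w)=\frac1\pi\mathbb E\operatorname{Im}\frac1{1/\Gamma-w}=\mathbb E\,\rho_\lambda\Big(w+E+\sum_{i=1}^KX_i-\eta\,\mathcal C\Big).\tag{5}$$
Moreover $D:=\pi^{-1}\mathbb E\operatorname{Im}G=\mathbb E\,p(X)$ is the density of $W-X'$ at $0$.

Fix $d>0$ such that $\theta:=\sup_IKg(g+d)<1$ and $Kd\le a-2$ on $I$. Then $g+d<1$. Define
$$b=\sup_{w\le1/(g+d)}(1-gw_+)^2p(w),$$
so that
$$p(w)\le Cb\quad(w\le1),\qquad\nu(x)\le\frac b{(x-g)^2}\quad(x\ge g+d).\tag{6}$$
The first lemma is a one-sided version of the stability estimate in [10]. In this form it needs no moment condition beyond (P) or (S).

**Lemma 1.** *There is a positive power $\delta_\lambda=\lambda^c$ such that for $0<\eta\le\lambda$:*

1. *$b\le C\big(\eta+\sup_{|v|\ge c}\rho_\lambda(v)\big)$.*
2. *Each of $|X-g|$, $|\Gamma-g|$, $|\xi-a|$, $|\zeta-a|$ exceeds $\delta_\lambda$ with probability at most $\delta_\lambda$.*
3. *$D\le Cb$, and $\mathbb E\big|\log|\Gamma|\big|+\mathbb E\big|\log|G|\big|\le C$.*

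*Proof.* Write $W=1/g-S$, where $S=\sum_{i=1}^K(X_i-g)-U$. The condition $W\le1/(g+d)$ means $S\ge t_0:=d/(g(g+d))$. Since $d':=t_0-Kd>0$, this forces either $U\le-d'$ or $X_i\ge g+d$ for some $i$. Hence
$$\mathbb P\big(X\notin(0,g+d)\big)\le Kb/d+\mathbb P(U\le-d').$$
When neither alternative occurs, $X\in(0,g+d)$ and
$$|X-g|=gX|S|\le\theta\max_i|X_i-g|+|U|.$$
Iterating over $m$ generations gives, for $0<u\le d'$,
$$\mathbb P\Big(|X-g|>\theta^m+\frac u{1-\theta}\Big)\le CK^m\big(b+\mathbb P(|U|\ge u)\big).\tag{7}$$

Next we bound the density of $S$ at $t=1/g-w\ge t_0$. In each alternative, integrate first over the exceptional variable. Put $S'=S-(X_1-g)$, and let $b_1$ be the supremum of the density of $U$ outside $(-d',d')$. For $0<\delta<t_0$, (6) gives
$$p(w)\le b_1+Kb(t-\delta)^{-2}+Kbd^{-2}\,\mathbb P(S'>\delta).$$
Multiplying by $(1-gw_+)^2\le\min(g^2t^2,1)$ yields
$$b\le b_1+\big[Kg^2(1-\delta/t_0)^{-2}+Kd^{-2}\,\mathbb P(S'>\delta)\big]\,b.$$
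Fix $\delta$ so that the first term in the bracket is uniformly less than $1$. By (7) with fixed $m$ and $u$, the second term is small when $b,\lambda,\eta$ are small. Also $b_1\le C\eta+\sup_{|v|\ge d'/2}\rho_\lambda(v)$, which tends to zero with $\lambda$ and $\eta$. So there is $b_0>0$ such that, for all small $\lambda$ and $\eta$,
$$b\le b_0\quad\Longrightarrow\quad b\le Cb_1\le b_0/2.\tag{8}$$

The quantity $(1/\Gamma-w)^{-1}$ in (5) is a diagonal Green function. Thus $b$ is continuous in $\eta>0$. For fixed $\eta$ it is continuous at $\lambda=0$, by strong resolvent convergence. At $\lambda=0$ it tends to zero with $\eta$, because $1/\Gamma\to1/g>1/(g+d)$. Therefore $b\le b_0$ at some fixed small $\eta$, for all small $\lambda$. Continuity and (8) carry the bound to all smaller $\eta$. This proves 1.

For 2, take $u=\sqrt\lambda$ in (7), with $m$ a small multiple of $\log(1/\lambda)$. Then use (4) and (F1).

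For 3, consider the density of $W-X'$ on $[-(1-g-d),\,1-g-d]$. There either $W\le1$ or $X'\ge g+d$, so by (6) this density is at most $Cb$. In particular $D\le Cb$. The density bounds near zero control $\mathbb E\log^+|X|$ and $\mathbb E\log^+|W-X'|^{-1}$. Equation (4) then controls $\mathbb E\log^+|W|$ and $\mathbb E\log^+|W-X'|$. Now apply (F2). ∎

From here on $\eta\le e^{-\ell^2}$.

**Lemma 2.**

1. *For $|w|\le1$ we have $e^{-C\ell}\le p(w)\le e^{-c\ell}$. In case (P), $p(w)=\lambda^{\alpha+o(1)}$. Under the hypothesis of (c), $p(w)\asymp\lambda^\alpha$.*
2. *For each $\varepsilon>0$ there is $\delta>0$ such that, for small $\lambda$, $p(w')\le e^{\varepsilon\ell}p(w)$ whenever $w,w'\in[-1,1]$ and $|w-w'|\le\delta$.*
3. *$p(0)^2\le e^{o(\ell)}p(g)$.*

*Proof.* The upper bounds in 1 follow from (6) and Lemma 1. The lower bounds follow from (5), which gives $p(w)\ge\frac12\inf_{|v|\le K+2}\rho_\lambda(v)$.

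In case (P), 2 follows from 1. In case (S), $\ell^{-1}\log\rho_\lambda(v)\to-\kappa|v|^\alpha$ uniformly on compact sets. For any $A$ we also have $\rho_\lambda\le e^{-A\ell}$ outside some fixed compact set. Hence, for suitable $\delta$ and $|v-v'|\le\delta$,
$$\rho_\lambda(v')\le e^{\varepsilon\ell/2}\rho_\lambda(v)+e^{-A\ell}.$$
Insert this in (5), and absorb the last term using 1 with $A$ large.

For 3, note that $p(g)$ is the mean of $\nu*\nu$ at the point $U-E-g-\sum_{i=3}^KX_i$. With probability at least $\frac12$ this point lies in a fixed bounded set. For $u$ in that set and large fixed $B$,
$$\nu*\nu(u)\ge\int_B^{2B}\nu(x)\nu(u-x)\,dx\ge c_B\inf_{|w|\le2/B}p(w)^2.$$
Apply 2. ∎

*The lower bound.—* Put $y=\exp\mathbb E\log Y$. Following [6], we control fluctuations by the Lyapunov exponent. The identity $Y=|\Gamma|^2(\eta+\sum_{i=1}^KY_i)$ gives
$$\mathbb E\log\frac{\eta+\sum_iY_i}{Y_1}=-2\,\mathbb E\log|\Gamma|\le C.$$
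The integrand dominates both $\log^+(Y_2/Y_1)$ and $\log^+(\eta/Y_1)$. By Jensen's inequality and Lemma 1,
$$\eta\le Cy,\qquad\mathbb E\big|\log(Y/y)\big|\le C,\qquad\mathbb E\big|\log(\operatorname{Im}G/y)\big|\le C.\tag{9}$$

Define
$$p_*=\inf_{|w-g|\le2\delta_\lambda}p(w),\qquad\tilde Y=\frac Y{1+|\Gamma|^2}.$$
Lemma 2 gives $p_*=e^{o(\ell)}p(g)$. If $\operatorname{Im}\omega<0$, then $\pi^{-1}\mathbb E\operatorname{Im}(\omega-\Gamma)^{-1}$ is the mean of $\nu$ under the projection of $\omega$. Thus (F1) implies
$$\mathbb E\operatorname{Im}\frac1{\omega-\Gamma}\ge cp_*\qquad\text{if in addition }|\omega-1/g|\le3\delta_\lambda.\tag{10}$$

**Proposition 3.** *Uniformly in $\eta$,*
$$y\ge(cp_*)^{\gamma+C\delta_\lambda},\qquad\mathbb E\,\tilde Y^{1/2}\le Cy^{1/2}.\tag{11}$$

*Proof.* Fix a forward path $x_0,\dots,x_{n+1}$. In this proof $\Gamma_k$ and $Y_k$ refer to $x_k$. We have $1/\Gamma_k=\zeta_k-\Gamma_{k+1}$, where $\zeta_0,\dots,\zeta_n,\Gamma_{n+1}$ are independent. Let $v_k=-\operatorname{Im}\zeta_k$. The fraction of the current that reaches $x_n$ is
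$$\phi_n=\prod_{k<n}\frac{Y_{k+1}}{v_k+Y_{k+1}}.$$
These fractions sum to at most $1$ over the $K^n$ choices of $x_n$. By symmetry,
$$\mathbb E\,\phi_n\le K^{-n}.\tag{12}$$

Let $\mathcal A$ be the event that $v_n\ge y/M$ and that, for all $0\le k\le n$,
$$|\zeta_k-a|\le\delta_\lambda,\qquad v_k\le My\,(3/2)^{\min(k,n-k)}.$$
By (9), $\mathbb E|\log(v_k/y)|\le C$. For large fixed $M$, the conditions on any one $\zeta_k$ therefore fail with probability at most $\frac12$. These failure probabilities sum to at most $C+n\delta_\lambda$. By independence,
$$\mathbb P(\mathcal A)\ge ce^{-2n\delta_\lambda}.\tag{13}$$

To estimate $\phi_n$, set
$$\psi_0=(\zeta_0-g-\Gamma_1)^{-1},\qquad\psi_k=\Gamma_k\psi_{k-1},\qquad j_k=|\psi_k|^2(v_k+Y_{k+1}).$$
Then $j_{k+1}=|\psi_k|^2Y_{k+1}=j_k-|\psi_k|^2v_k$, so
$$\phi_n=\frac{j_n}{j_n+\sum_{k<n}|\psi_k|^2v_k}.$$
Run the recursion in the other direction, with $\hat\Gamma_{-1}=g$ and $\hat\Gamma_k=(\zeta_k-\hat\Gamma_{k-1})^{-1}$. Induction gives
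$$\psi_k=\hat\Gamma_k\psi_{k+1}+\hat\Gamma_0\cdots\hat\Gamma_k,\qquad\psi_n=\hat\Gamma_0\cdots\hat\Gamma_{n-1}\,\mathcal G,\qquad\mathcal G:=\frac1{1/\hat\Gamma_n-\Gamma_{n+1}}.$$

Since $g^2<\frac12$, another induction shows that on $\mathcal A$
$$|1/\hat\Gamma_k-1/g|\le3\delta_\lambda,\qquad|\hat\Gamma_k-g|\le2\delta_\lambda.$$
With $g_\pm=g\pm2\delta_\lambda$, it follows that $|\psi_k|\le Cg_+^k+g_+^{n-k}|\psi_n|$. As $\frac32g_+^2$ stays below $1$,
$$\sum_{k<n}|\psi_k|^2v_k\le Cy(1+|\psi_n|^2)\le C(y+j_n).$$
Hence $\phi_n\ge c\min(1,j_n/y)$ on $\mathcal A$.

On the same event, $\operatorname{Im}\hat\Gamma_{n-1}\le\sum_{k<n}g_+^{2(n-k)}v_k\le Cv_n$. Therefore
$$\operatorname{Im}\mathcal G=|\mathcal G|^2\big(v_n+Y_{n+1}+\operatorname{Im}\hat\Gamma_{n-1}\big)\le C|\mathcal G|^2(v_n+Y_{n+1}),$$
and $j_n\ge cg_-^{2n}\operatorname{Im}\mathcal G$. With (12) we obtain, for every $n\ge0$,
$$\mathbb E\Big[\min\big(1,\ g_-^{2n}\operatorname{Im}\mathcal G/y\big);\ \mathcal A\Big]\le CK^{-n}.\tag{14}$$

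For the first claim we may assume $y\le1$. Take the largest $n$ with $g_-^n\ge y$. On $\mathcal A$ we have $\operatorname{Im}\mathcal G\le1/v_n\le M/y$, so the minimum in (14) is at least $y\operatorname{Im}\mathcal G/M$. Averaging over $\Gamma_{n+1}$ by (10), and using (13), gives
$$yp_*\le C\big(Ke^{-2\delta_\lambda}\big)^{-n}\le Cy^{2\beta-C\delta_\lambda}.$$
This is the first inequality in (11).

For the second, observe that $\operatorname{Im}\mathcal G\ge c\tilde Y_{n+1}$ on $\mathcal A$, and that $\tilde Y_{n+1}$ is independent of $\mathcal A$. Then (13) and (14) give, for all $n$,
$$\mathbb P\big(\tilde Y\ge yg_-^{-2n}\big)\le C\big(Ke^{-2\delta_\lambda}\big)^{-n}.$$
Since $Kg>1$, summing this tail bound proves the claim. ∎

We can now remove $\eta$. For almost every $E$ the boundary values of $\Gamma$ and $G$ exist almost surely. The number $y$ is bounded below by (11), and above by $CD$ because of (9) and Jensen's inequality. Let $\eta\downarrow0$ along a sequence on which $y$ converges, and keep the name $y$ for the limit.

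By Fatou's lemma, (9) and (11) persist. In particular $Y>0$ almost surely, and $\rho_{\rm typ}\asymp y$. The projections converge in distribution. Since $\rho_\lambda$ is bounded and continuous, $p$ and $D$ converge by (5) and its analogue with $K+1$ summands. Thus (3)–(6), (10) and both lemmas hold at $\eta=0$, and
$$D=\pi^{-1}\mathbb E\operatorname{Im}G(E+i0)=\rho_{\rm DOS}(E,\lambda)\quad\text{for a.e. }E\in I.$$
The averaged spectral measure has a density bounded by $\|\rho_\lambda\|_\infty$. The last identity shows that on $I$ it equals the average of the *ac* parts. The singular part therefore vanishes on $I$ almost surely, at every site. From now on $\eta=0$.

*The upper bound.—* For $2\beta<s\le2$ define
$$h_s(x)=\mathbb E\left(\frac Y{|1-x\Gamma|^2}\right)^{s/2},\qquad F_s(w)=\mathbb E\left(\frac Y{|w-\Gamma|^2}\right)^{s/2}=|w|^{-s}h_s(1/w).$$
By (5), $h_2=\pi p$ and $F_2=\pi\nu$. Jensen's inequality gives $h_s\le(\pi p)^{s/2}$.

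Put $k_s=K$ for $s<2$, and $k_2=1$. Then
$$h_s(x)\le k_s\,\mathbb E\,F_s(\xi-x).\tag{15}$$
For $s=2$ this is (4). For $s<2$, write
$$\frac Y{|1-x\Gamma|^2}=\frac{\sum_{i=1}^KY_i}{|\zeta-\Gamma_1-x|^2}.$$
Use the subadditivity of the power $s/2$ and the symmetry among the $K$ branches, and then replace $\zeta$ by $\xi$ using (F2).

We also need
$$\int F_s(w)(1+w^2)^{s/2-1}\,dw\le C\,\mathbb E\,\tilde Y^{1-s/2}\le Cy^{1-s/2}.\tag{16}$$
For fixed $\Gamma$, both the integral and $\tilde Y$ are invariant under $\Gamma\to-1/\Gamma$, as one sees by substituting $w\to-1/w$. So we may assume $|\Gamma|\le1$. The integral is then at most $Y^{1-s/2}\int(1+u^2)^{-s/2}du$. The last step in (16) follows from (11).

**Proposition 4.** *Uniformly for $s\le2$ with $s-2\beta$ bounded below by a positive constant,*
$$\mathbb E\,h_s(X)\le e^{o(\ell)}\,p(g)\,y^{1-s/2}.$$

*Proof.* Let $\alpha'=\min(\alpha/2,1)$. Fix a small $\varepsilon>0$ such that $r=1+\varepsilon$ satisfies $r(1-\alpha')<1$. For large fixed $B$ and $|x|\ge B$,
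$$\nu(x)\le e^{\varepsilon\ell}p(0)\,x^{-2},\qquad\rho_\lambda(x),\ f(x),\ p(x)\le e^{\varepsilon\ell}p(0)\,|x|^{-1-\alpha'}.\tag{17}$$
The bound on $\nu$ is Lemma 2(2). The bound on $\rho_\lambda$ follows from (P) or (S) and Lemma 2(1). For $f$ and $p$, a large sum in (4) must contain a summand of comparable size, and we integrate over that summand first. Here the bounds on $\nu$ and $\rho_\lambda$ are used with $\varepsilon/2$.

Consider the stationary chain in which $X_0$ has density $\nu$ and
$$W_n=\xi_n-X_{n-1},\qquad X_n=1/W_n,$$
with independent copies $\xi_n$ of $\xi$. Put $t_n=1/g-X_n$ and $A_n=|X_1\cdots X_n|$, with $A_0=1$.

Fix $\delta>0$, small depending on $\varepsilon$ and $B$. Set $\tau=0$ if $|1/X_0-g|\le\delta$. Otherwise let $\tau$ be the first $n\ge1$ for which
$$|W_n-g|\le\delta(1+|t_{n-1}|).\tag{18}$$
Iterating (15) up to this time gives
$$\mathbb E\,h_s(X_0)\le\mathbb E[h_s(X_0);\tau=0]+\sum_{n=1}^Nk_s^n\,\mathbb E[A_{n-1}^sF_s(W_n);\tau=n]+k_s^N\,\mathbb E[A_N^sh_s(X_N);\tau>N].\tag{19}$$

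*Decay before stopping.* Let $\Phi_n=A_n/|t_n|$. The identities $t_n=(W_n-g)/(gW_n)$ and $W_n-g=t_{n-1}+\xi_n-a$ give
$$\frac{\Phi_n}{\Phi_{n-1}}=\frac{g\,|t_{n-1}|}{|t_{n-1}+\xi_n-a|}.\tag{20}$$
On $\{\tau>n\}$ we have $|t_j|\ge\delta$ for $j\le n$, and the ratio (20) is at most $g/\delta$. If also $|\xi_n-a|\le\delta_\lambda$, the ratio is at most $g/(1-\delta_\lambda/\delta)$. By Lemma 1(2), for every fixed $m\ge1$,
$$\mathbb E[\Phi_n^m;\tau>n]^{1/m}\le C(g+C\delta_\lambda)^n.\tag{21}$$
Note that $k_s(g+C\delta_\lambda)^s$ is uniformly less than $1$ for small $\lambda$.

*The first and last terms of (19).* The first term equals $\int_{|w-g|\le\delta}|w|^sF_s(w)p(w)\,dw$. By Lemma 2(2) and (16), it is at most $Ce^{\varepsilon\ell}p(g)y^{1-s/2}$.

In the last term, $A_N^sh_s(X_N)\le\Phi_N^s\,(1+\pi t_N^2p(X_N))$. The second factor has a finite $r$-th moment by (17), and this moment does not depend on $N$. Hölder's inequality and (21) show that the last term vanishes as $N\to\infty$.

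*The stopped terms.* Given the past, $W_n$ has density $f(w+X_{n-1})$. Write $t=1/g-X$, and let $\chi$ be the indicator of $|w-g|\le\delta(1+|t|)$. Where $\chi=1$ we have $1+|w|\le3(1+|t|)$, and hence
$$|t|^s\le3(1+|t|)^2(1+w^2)^{s/2-1}.$$
Substitute $A_{n-1}=\Phi_{n-1}|t_{n-1}|$ and apply Hölder's inequality at each fixed $w$. By stationarity, (21) and (16),
$$\mathbb E[A_{n-1}^sF_s(W_n);\tau=n]\le C(g+C\delta_\lambda)^{s(n-1)}\,\Theta\,y^{1-s/2},$$
where
$$\Theta^r=\sup_w\ \mathbb E\Big[\big((1+|t|)^2f(w+X)\,\chi\big)^r\Big].$$

We split this expectation in two. If $1+|t|\le\delta^{-1/2}$, then $\chi=1$ requires $|w-g|\le\delta^{1/2}$. Since $\mathbb Ef(w+X)=p(w)$ and $\|f\|_\infty\le C/\lambda\le Ce^\ell$, this part is at most $Ce^{2\varepsilon\ell}p(g)$.

If $1+|t|>\delta^{-1/2}$, then $\chi=1$ requires $|w+X|\ge|X|/2\ge B$. By (17) and Lemma 2(3), this part is at most
$$C\big(e^{\varepsilon\ell}p(0)\big)^{1+r}\int_1^\infty x^{r(1-\alpha')-2}\,dx\le Ce^{4\varepsilon\ell}p(g).$$

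As $p(g)\ge e^{-C\ell}$, we conclude that $\Theta\le Ce^{C'\varepsilon\ell}p(g)$, with $C'$ independent of $\varepsilon$. Sum over $n$ in (19), let $\lambda\downarrow0$, and then let $\varepsilon\downarrow0$. ∎

*Proof of the theorem.—* Proposition 4 with $s=2$ gives $D\le e^{o(\ell)}p(g)$. Conversely, $D=\mathbb E\,p(X)\ge p_*/2$. Thus $\log(1/D)\asymp\ell$, and both $p(g)$ and $p_*$ equal $D^{1+o(1)}$.

**(a)** Proposition 3 gives $y\ge D^{\gamma+o(1)}$. Since $|1-x\Gamma|^2\le(1+x^2)(1+|\Gamma|^2)$, Lemma 1(2) and (9) imply
$$h_s(x)\ge c\,\mathbb E\,\tilde Y^{s/2}\ge cy^{s/2}\qquad(|x|\le1).\tag{22}$$
Proposition 4 then yields $y^{s-1}\le D^{1+o(1)}$ for each $s>2\beta$. Letting $s\downarrow2\beta$ gives $y\le D^{\gamma+o(1)}$. The fluctuation bound is (9).

**(b)** We have $\operatorname{Im}G=|G|^2\sum_{i=1}^{K+1}Y_i$. Subadditivity, symmetry, and (F2) applied to $\Gamma'$ give
$$\mathbb E(\operatorname{Im}G)^{s/2}\le(K+1)\,\mathbb E\left(\frac{\sum_{i\le K}Y_i}{|1/\Gamma-\Gamma'|^2}\right)^{s/2}\le(K+1)\,\mathbb E\,h_s(X).$$
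By Proposition 4 and (a), this is at most $D^{1+(1-s/2)\gamma+o(1)}$. That is the required upper bound for $q>\beta$. For $q\le\beta$, apply Jensen's inequality, let $s\downarrow2\beta$, and use $1+(1-\beta)\gamma=\beta\gamma$.

For the lower bounds, Jensen's inequality first gives $\mathbb E(\operatorname{Im}G)^q\ge cy^q$. Next, with probability at least $\frac12$ we have both $|1/\Gamma-1/g|\le3\delta_\lambda$ and $-\operatorname{Im}(1/\Gamma)\ge cy$. On this event $\operatorname{Im}G\le C/y$. Averaging over $\Gamma'$ by (10) gives $\mathbb E(\operatorname{Im}G)^q\ge cy^{1-q}p_*$. The two lower bounds together prove (b).

**(c)** Here $p_*\asymp\lambda^\alpha$ and $b\le C\lambda^\alpha$, so $D\asymp\lambda^\alpha$. Since $\ell\delta_\lambda\to0$, (11) gives $y\ge c\lambda^{\alpha\gamma}$.

For the upper bound take $s=2\beta+1/\ell$. Use (19) with $X_0=g$, and with $\tau$ now the first $n$ for which $W_n<1$. Before this time $X_n\in(0,1]$. So $t_n\asymp1$ and the ratios (20) are bounded, which gives
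$$\mathbb E[A_n^s;\tau>n]\le C(g^s+C\delta_\lambda)^n,\qquad K(g^s+C\delta_\lambda)\le1-c/\ell.$$
Because $h_s$ is bounded, the last term of (19) vanishes as $N\to\infty$.

At time $\tau$, the variable $\xi$ takes a value $u=w+x<2$, where $w<1$ and $0<x\le1$. By (4), one of the $K$ variables $-\lambda V,\ X_2-g,\dots,X_K-g$ is then at least $(a-u)/K\ge d$. Using (6) and the tail of $\rho$,
$$f(w+x)\le\frac{C\lambda^\alpha}{1+|w|}\le C\lambda^\alpha(1+w^2)^{s/2-1}.$$
Summing (19) with the help of (16) yields
$$h_s(g)\le C\ell\,\lambda^\alpha y^{1-s/2}.\tag{23}$$

The factor $\ell$ also appears in a lower bound. Let $m\le c\ell$ with $c$ small. With probability at least $\frac34$, all forward Green functions in generations $0$ to $m$ are within $\delta_\lambda$ of $g$. The recursion then gives $Y\le Cg^{2m}\sum_{|x|=m}\tilde Y_x$. By (9), $Y\ge cy$ with probability at least $\frac34$. The subadditivity of $\min(1,\cdot)$ therefore implies
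$$K^m\,\mathbb E\min\big(1,g^{2m}\tilde Y/y\big)\ge c.$$
Now $K\le g^{-s}$, and $\sum_{m\ge0}g^{-sm}\min(1,g^{2m}u)\le Cu^{s/2}$ for all $u>0$. Summing over $m\le c\ell$ gives $\mathbb E\,\tilde Y^{s/2}\ge c\ell\,y^{s/2}$.

Together with (22) and (23), this shows $y^{s-1}\le C\lambda^\alpha$. Since $1/(s-1)=\gamma-O(1/\ell)$, we obtain $y\le C\lambda^{\alpha\gamma}$.

**(d)** By (9), along a subsequence $Y/\rho_{\rm typ}$ converges in distribution to some $\mathcal Y\in(0,\infty)$. Since $\Gamma\to g$ in probability,
$$\mathcal Y\overset d=g^2(\mathcal Y_1+\dots+\mathcal Y_K)$$
with independent copies $\mathcal Y_i$. This is a fixed-point equation of the kind studied in [15]. The function $\Lambda(u)=-\log\mathbb Ee^{-u\mathcal Y}$ satisfies $\Lambda(u)=K\Lambda(g^2u)$. Hence $u^{-\beta}\Lambda(u)$ is a positive function of $\log u$ with period $2L$.

Finally, $G\to G_0=(1/g-g)^{-1}$ in probability. The limit of $\operatorname{Im}G/\rho_{\rm typ}$ therefore has Laplace exponent $(K+1)\Lambda(G_0^2u)$, which has the stated form. ∎

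*Discussion.—* The exponent $\gamma$ is the solution greater than $1$ of
$$|E|=K^{\gamma/(1+\gamma)}+K^{1/(1+\gamma)}.$$
It tends to $1$ at the band edge, where the typical and mean densities merge on the logarithmic scale. This agrees with the gradual crossover suggested in [3]. It diverges as $|E|\uparrow K+1$, the weak-disorder position of the mobility edge.

The length $R$ in (2) is, to leading order, the path length at which the proof of Proposition 3 gives the sharp bound. It is a natural value for the tunneling distance discussed in [3], although we prove no statement about time evolution. It is of order $\lambda^{-2}$ for Gaussian disorder and $\log(1/\lambda)$ for Cauchy disorder.

The estimates are not uniform at the two ends of the range (1), so they do not describe the critical behavior at the mobility edge. The function $\Pi$ in (d), the moments of order $q>1$, and the $o(1)$ correction in the Gaussian case also remain to be determined.
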